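\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\cC}{\mathcal C}
\newcommand{\tU}{\widetilde U}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\Res}{Res}

\title[Characters and tensor products in type D$_{2|1;\alpha}$]{Characters and tensor products of representations of the quantum affine superalgebra of type D$_{2|1;\alpha}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

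\begin{document}

\begin{abstract}
We determine the $q$-characters of all finite-dimensional irreducible representations of the quantum affine superalgebra of type D$_{2|1;\alpha}$, for every $\alpha\ne0,-1$ and generic $q$. The representations are labeled by multicurves on an abelian covering of the thrice-punctured sphere. Their $q$-characters are products of Chebyshev polynomials in traces of products of $2\times2$ matrices. The composition factors of a tensor product are found by resolving crossings. The normalized $R$-matrix is regular and invertible exactly when the two multicurves are disjoint.
\end{abstract}

\maketitle

\section{Introduction}

Finite-dimensional representations of quantum affine algebras are the main source of trigonometric solutions of the Yang-Baxter equation. Three basic problems about them are to find the $q$-characters \cite{FR99} of irreducible modules, to decompose tensor products, and to locate the singularities of $R$-matrices. In this paper we solve these problems for the exceptional family of superalgebras D$_{2|1;\alpha}$.

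In the supersymmetric setting, $q$-characters are best understood in type A, see \cite{L25} and the references there. For orthosymplectic Yangians, the list of highest weights was recently completed in \cite{HL26}. In type D$_{2|1;\alpha}$, the loop generators were constructed in \cite{HSTY08}, and an $18$-dimensional module $V$ was found in \cite{FJM22}. Dahiya and Mukhin \cite{DM26} wrote $V$ in the Drinfeld-Jimbo realization and studied $V(z)\otimes V$ by computer. They found composition factors of dimensions $66$ and $258$ at six values of $z$, and a direct sum of modules of dimensions $1$ and $323$ at $z=1$. They noted that no systematic way to obtain such information, even dimensions, was available. They also asked for an analog of \cite[Theorem 6.7]{FM01}, which relates poles of $R$-matrices to reducibility.

Our answer, see Theorems \ref{main} and \ref{R thm}, is in terms of a surface $\Sigma$ glued from ideal triangles whose sides are labeled by the affine roots $A_{i,a}$. The irreducible modules $L(\mu)$ correspond to multicurves $\mu=n_1\gamma_1+\dots+n_r\gamma_r$ on $\Sigma$, and
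$$\chi_q(L(\mu))=S_{n_1}(t_{\gamma_1})\cdots S_{n_r}(t_{\gamma_r}).$$
Here $S_n$ is the Chebyshev polynomial of the second kind, and $t_\gamma$ is the trace of a product of $2\times2$ matrices read off along $\gamma$. The Grothendieck ring is the skein algebra of $\Sigma$, and the irreducible modules form the band basis of \cite{T14}. (For the role of this basis in cluster algebras, see \cite{QS26}.) A tensor product of two irreducible modules is completely reducible if and only if the multicurves are disjoint, and if and only if the $R$-matrix is regular and invertible. In particular, every non-trivial irreducible module is imaginary. The module $V$ corresponds to a hexagon, the equality $18^2=66+258$ is a skein relation, and $323=S_2(18)$.

The proof has three steps and uses no computer calculation beyond the existence of $V$. First, we show that $t_\gamma$ is the $q$-character of a module. We lift $\gamma$ through a tower of cyclic coverings, as in \cite{Ho81}, until it supports a thin module of the kind considered in \cite{FJM22}. We then descend by a specialization modeled on the fusion product of \cite{He07}. The quiver we use is the analog of the one in \cite{HeL16}, and coverings of quivers were applied to $q$-characters in \cite{NW26}. Second, we regard $q$-characters as positive functions on Teichm\"uller space and use twists along curves to restrict the composition factors. Related arguments for positive bases of skein algebras appear in \cite{MQ23} and \cite{LTY19}. Third, we use self-duality to treat parallel curves.

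We do not treat types F$_{3|1}$ and G$_{2|1}$, and we do not determine the orders of the poles of $R$-matrices.

\medskip

Section \ref{sec alg} establishes the properties of $q$-characters that we need. Section \ref{sec curves} introduces the surface, and Section \ref{sec modules} constructs modules from curves. The character formula is proved in Section \ref{sec char}. Section \ref{sec R} is about $R$-matrices.

\section{The quantum affine superalgebra}\label{sec alg}

The following conventions are in force throughout.
\begin{enumerate}
\item Let $\mathrm I=\{1,2,3\}$. When $i,j,k$ appear together as colors, $\{i,j,k\}=\mathrm I$. Let $\alpha_1+\alpha_2+\alpha_3=0$. Fix $q$ with $q^2\ne1$ and a value of $\log q$, and set $q_i=q^{\alpha_i}$.
\item We assume that $q_i\neq1$ for all $i$ and that the group $\Gamma\subset\C^\times$ generated by $q_1,q_2,q_3$ is torsion free. For $(\alpha_1,\alpha_2)=(1,\alpha)$ with $\alpha\ne0,-1$, this excludes countably many values of $\log q$. For rational $\alpha$ it says that $q$ is not a root of unity.
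\item We use the all-fermionic Cartan matrix: $B_{ij}=\alpha_k$, $B_{0i}=B_{i0}=\alpha_i$, and the diagonal entries are zero. The root lattice $\Lambda$ has a basis $\beta_i$, $i\in\mathrm I$, with $(\beta_i,\beta_j)=B_{ij}$. The height of $\sum c_i\beta_i$ is $\sum c_i$. We set $\theta=\beta_1+\beta_2+\beta_3$.
\item Brackets are supercommutators. We allow odd homomorphisms, so a module is isomorphic to its parity shift.
\end{enumerate}
Choose a homomorphism $\phi:\Gamma\to\Z$ which is non-zero on each $q_i$. The matrix $(\phi(q^{B_{ij}}))_{i,j\in \mathrm I}$ has determinant $2\prod_i\phi(q_i)\ne0$. Therefore
\begin{equation}\label{nondeg}
\lambda\in\Lambda,\quad q^{(\beta_i,\lambda)}=1\ \text{ for all }i\in\mathrm I\quad\Longrightarrow\quad\lambda=0.
\end{equation}

\subsection{Drinfeld-Jimbo realization}
The algebra $U=U_q\tilde{\mathrm D}_{2|1;\alpha}$ has commuting even generators $K_i^{\pm1}$ and odd generators $E_i,F_i$, $0\le i\le3$. The relations are
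$$K_iE_jK_i^{-1}=q^{B_{ij}}E_j,\qquad K_iF_jK_i^{-1}=q^{-B_{ij}}F_j,\qquad [E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q-q^{-1}},$$
together with $K_0K_1K_2K_3=1$, $E_i^2=F_i^2=0$, and the cubic Serre relations, see \cite{HSTY08}. We use the coproduct
$$\Delta K_i=K_i\otimes K_i,\qquad \Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i.$$
Up to rescaling generators by $K_i^{\pm1/2}$, the coproduct of \cite{DM26} is the opposite one. This does not affect our results. Since $B_{ii}=0$, the square of the antipode is the identity.

The algebra $U$ is $\Lambda$-graded, with $\deg E_i=\beta_i$ for $i\in\mathrm I$ and $\deg E_0=-\theta$. The automorphism $\tau_z$ multiplies $E_0$ by $z$ and $F_0$ by $z^{-1}$, and $M(z)$ denotes the pull-back of a module $M$ by $\tau_z$.

Let $\cC$ be the category of finite-dimensional $U$-modules in which every joint eigenvalue of $(K_i)_{i\in\mathrm I}$ has the form $(q^{(\beta_i,\lambda)})_{i\in\mathrm I}$ with $\lambda\in\frac12\Lambda$. By \eqref{nondeg}, such modules are graded by $\lambda$. The category $\cC$ is closed under tensor products and duals. It contains the $18$-dimensional irreducible module $V$ of highest weight $\theta$, see \cite[Section 5.2]{DM26}.

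\subsection{New Drinfeld realization and $q$-characters}
For $j\in\mathrm I$ and $a\in\C^\times$, the affine root is the triple of rational functions
$$A_{j,a}(z)=\Big(\frac{q^{B_{ij}}z-a}{z-q^{B_{ij}}a}\Big)_{i\in\mathrm I}.$$
Let $\tU$ be the algebra generated by the coefficients of odd currents $X_i^\pm(z)=\sum_{r\in\Z}X^\pm_{i,r}z^{-r}$ and commuting even currents $K_i^\pm(z)=\sum_{\pm r\ge0}K^\pm_{i,r}z^{-r}$, $i\in\mathrm I$, with relations $K^+_{i,0}K^-_{i,0}=1$ and
\begin{equation}\label{Dr}
K_i^\epsilon(z)X_j^\pm(w)=A_{j,w}(z)_i^{\pm1}X_j^\pm(w)K_i^\epsilon(z),\qquad
[X^+_{i,r},X^-_{j,s}]=\delta_{ij}\frac{K^+_{i,r+s}-K^-_{i,r+s}}{q-q^{-1}}.
\end{equation}
The rational function is expanded at $z=\infty$ for $\epsilon=+$ and at $z=0$ for $\epsilon=-$. We impose no other relations on $\tU$.

\begin{thm}[\cite{HSTY08}]\label{HSTY}
There is a surjective homomorphism $\tU\to U$ sending $X^+_{i,0}$, $X^-_{i,0}$, $K^\pm_{i,0}$ to $E_i$, $F_i$, $K_i^{\pm1}$. The image of $X^\pm_{i,r}$ has degree $\pm\beta_i$ and is multiplied by $z^r$ under $\tau_z$. The image of $K_i^{-1}X^-_{i,1}$ is a linear combination of products of $E_0,E_j,E_k$, each taken once. \qed
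\end{thm}

See Theorem 6.6 in \cite{HSTY08}. The last assertion is part of the construction of the loop generators, which follows \cite{B94}: this element is a positive real root vector. We need no injectivity statement.

Define $H_i$ by $K^+_{i,1}=(q-q^{-1})K_iH_i$. Then $[H_i,X^\pm_{j,r}]=\pm[B_{ij}]X^\pm_{j,r+1}$, where $[x]=(q^x-q^{-x})/(q-q^{-1})$. Similarly, $K^-_{i,-1}$ gives an element which lowers $r$. Hence, in a finite-dimensional $\tU$-module $M$, the map $w^r\mapsto X^\pm_{j,r}$ factors through the quotient of $\C[w^{\pm1}]$ by a non-zero ideal. By \eqref{Dr}, $K_i^+(z)$ and $K_i^-(z)$ are then expansions of one rational function.

The joint eigenvalues $m=(m_i(z))_{i\in\mathrm I}$ of these functions are called $\ell$-weights. They satisfy $m_i(0)m_i(\infty)=1$. The $q$-character $\chi_q(M)$ is their formal sum with multiplicities. Decomposing the quotient of $\C[w^{\pm1}]$ according to the points $w=a$, we see that $X^-_{j,r}$ maps the generalized eigenspace of $m$ to the sum of those of $mA_{j,a}^{-1}$.

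Let $L(\Psi)$ be the irreducible $\tU$-module generated by a vector which is killed by all $X^+_{i,r}$ and on which the $K_i^\pm(z)$ act by a given collection of series $\Psi$. By \eqref{nondeg}, every finite-dimensional irreducible module has this form. Its $q$-character is $\Psi$ times a polynomial in the $A_{i,a}^{-1}$ with constant term $1$.

For $v=(i,a)$, let $\ord_vm$ be the order of $m_i(z)$ at $z=a$.

\begin{lem}\label{rank one}
Let $M$ be a finite-dimensional $\tU$-module and let $i\in\mathrm I$. Then $\chi_q(M)$ is a sum of blocks of the form
$$m\prod_a(1+A_{i,a}^{-1})^{p_a},\qquad p_a=\max(0,-\ord_{(i,a)}m).$$
If $M=L(m)$, then the coefficient of $mA_{i,a}^{-1}$ in $\chi_q(M)$ is $p_a$.
\end{lem}
\begin{proof}
Restrict $M$ to the subalgebra generated by $X_i^\pm(z)$ and all $K_j^\pm(z)$. Each composition factor is determined by its highest $\ell$-weight $m$, and can be realized as follows. The form $\langle f,g\rangle=\sum_{a\in\C^\times}\Res_{w=a}fg\,m_i\,dw/w$ is non-degenerate on $N=\C[w^{\pm1}]/\prod_a(w-a)^{p_a}$. On $\bigwedge N$, let $X^-_{i,r}$ be exterior multiplication by $w^r$, and let $(q-q^{-1})X^+_{i,r}$ be contraction with $w^r$. Let $K_j^\pm(z)$ be $m_j(z)$ times the automorphism induced by multiplication by $A_{i,w}(z)_j^{-1}$ on $N$. This is an irreducible module whose $q$-character is the displayed block.

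In $L(m)$, a combination of the $X^-_{i,r}$ applied to the highest weight vector vanishes exactly when it is killed by all $X^+_{i,s}$. So the space of such vectors is $N$, which proves the last claim.
\end{proof}

\begin{prp}\label{mult}
For $M,M'\in\cC$ we have $\chi_q(M\otimes M')=\chi_q(M)\chi_q(M')$.
\end{prp}
\begin{proof}
Write $O_n$ for a sum of tensors whose first factors have height at most $-n$. It is enough to prove
\begin{equation}\label{triang}
\Delta K_j^+(z)=K_j^+(z)\otimes K_j^+(z)+O_1.
\end{equation}
By Theorem \ref{HSTY}, $\Delta X^-_{i,1}$ is the sum of $1\otimes X^-_{i,1}+X^-_{i,1}\otimes K_i+O_2$ and of terms whose first factor $u$ has degree $\beta_j$, $\beta_k$, or $\beta_j+\beta_k$. We claim that the latter terms vanish. Take those of maximal height. Since $X^-_{i,1}$ supercommutes with $E_j$ and $E_k$, so do their first factors. For $u=K_j^{-1}K_k^{-1}(bE_jE_k+cE_kE_j)$ this gives
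$$(q_ic-b)E_jE_kE_j=0,\qquad (q_ib-c)E_kE_jE_k=0.$$
These cubic monomials are non-zero (already in $V$), so $b=c=0$. For $u=K_j^{-1}E_j$ we have $[E_k,u]=K_j^{-1}(q_iE_kE_j+E_jE_k)\ne0$, and the case of $\beta_k$ is symmetric. The claim follows.

Now $K_iH_i=[E_i,X^-_{i,1}]$ gives
$$\Delta H_i=H_i\otimes1+1\otimes H_i+\sum_{j\ne i}w_{ij}\otimes E_j+O_2$$
for some $w_{ij}\in U$. Apply $\Delta$ to $[H_i,F_j]=-[B_{ij}]X^-_{j,1}$ and compare the terms with first factor of degree $-\beta_j$. We obtain $w_{ij}=-(q-q^{-1})[B_{ij}]X^-_{j,1}$. Taking repeated brackets with $\Delta H_i$, $i\ne j$, we get by induction
$$\Delta X^-_{j,r}=1\otimes X^-_{j,r}+\sum_{s=1}^rX^-_{j,s}\otimes K^+_{j,r-s}+O_2,\qquad r\ge1.$$
The bracket with $\Delta E_j$ gives \eqref{triang}.
\end{proof}

For $r\ne0$, let $h_{i,r}$ be the coefficient of $z^{-r}$ in $\log(K_i^\pm(z)/K^\pm_{i,0})$. Its value on $A_{j,a}$ is $(q^{rB_{ij}}-q^{-rB_{ij}})a^r/|r|$, and
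\begin{equation}\label{det}
\det\big(q^{rB_{ij}}-q^{-rB_{ij}}\big)_{i,j\in\mathrm I}=2\prod_{i\in\mathrm I}(q_i^r-q_i^{-r})\ne0.
\end{equation}
Hence the affine roots are multiplicatively independent.

\begin{prp}\label{descent}
The action of $\tU$ on every $L(\Psi)$ factors through $U$.
\end{prp}
\begin{proof}
Let $Z$ be the set of highest $\ell$-weights of irreducible modules in $\cC$. By Proposition \ref{mult}, $Z$ is a monoid. We first show that the group it generates contains every $A_{i,a}$.

The $i$-th component of the highest $\ell$-weight of $V$ equals $q_i^{-1}$ at $\infty$ and $q_i$ at $0$. So it has a zero and a pole in $\C^\times$. Choose two shifts of $V$ with highest $\ell$-weights $m,m'$ such that $m_i$ has a pole at $a$ and $m_i'$ has a zero at $a$. By Lemma \ref{rank one}, $mm'A_{i,a}^{-1}$ occurs more often in their tensor product than in $L(mm')$. It is therefore the highest $\ell$-weight of another composition factor. Thus both $mm'$ and $mm'A_{i,a}^{-1}$ are in $Z$.

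Map $Z$ to the group $(\C^\times)^3\times\C^{6n}$ with coordinates $K_i$ and $h_{i,r}$, $0<|r|\le n$. The Zariski closure of the image is a closed submonoid, hence a subgroup, so it contains the images of all $A_{i,a}$. A proper closed subgroup is annihilated by a non-trivial character of $(\C^\times)^3$ or by a non-zero linear form in the $h_{i,r}$. This is excluded by \eqref{nondeg} and \eqref{det}. So no non-zero polynomial in $K_i^{\pm1},h_{i,r}$ vanishes on $Z$.

Let $J$ be the kernel of $\tU\to U$. It is a graded ideal. By \eqref{Dr}, an element of $J$ of degree zero acts on the highest weight vector of $L(\Psi)$ by such a polynomial, evaluated at $\Psi$. This polynomial vanishes on $Z$, so it is zero. Hence the submodule $JL(\Psi)$ does not contain the highest weight vector, and it is zero.
\end{proof}

\section{Curves}\label{sec curves}

\subsection{The surface}
Consider the quiver with vertices $(i,a)\in\mathrm I\times\C^\times$ and arrows
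$$(i,a)\to(j,aq_k^{-1}).$$
We call $i$ the color of $(i,a)$. The number $\ord_vA_w^{-1}$ is $-1$ if $w\to v$, is $1$ if $v\to w$, and is zero otherwise.

Since $q_1q_2q_3=1$, each arrow lies in one oriented $3$-cycle, and each vertex lies in two. For each $3$-cycle take an oriented ideal triangle, and label its sides counterclockwise by the vertices of the cycle. Gluing the sides with equal labels gives an oriented surface $\Sigma$. The vertices of the quiver are the sides of the triangles, and the arrows are their corners.

Forgetting $a$ makes $\Sigma$ a disconnected covering of the thrice-punctured sphere, on which $\C^\times$ acts by rescaling $a$. The monodromies around the punctures are $q_i^{\pm2}$. They have infinite order, so infinitely many triangles meet at each ideal vertex.

A \emph{curve} is an isotopy class of non-contractible simple closed curves on $\Sigma$. A \emph{multicurve} is a finite sum $\mu=\sum n_j\gamma_j$, $n_j\in\Z_{\ge0}$, of distinct disjoint curves. We write $\nu\le\mu$ if $\nu$ is obtained by decreasing the $n_j$. Two multicurves are \emph{disjoint} if they have disjoint representatives. In particular, they may have common components.

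For example, for $b\in\C^\times$ the six sides $(i,bq_i^{\pm1})$ are joined by the arrows $(i,bq_i^{-1})\to(j,bq_j)$, $i\ne j$. The curve which cuts off these six corners is called a \emph{hexagon}. Every corner is cut off by a hexagon.

A curve is represented by a unique closed path without backtracking in the dual trivalent graph. Let $h(c)$ be the number of times a multicurve cuts off the corner $c$, and let $N_v$ be the number of times it crosses the side $v$. Let $c,c'$ be the arrows into $v$ and $\bar c,\bar c'$ the arrows out of $v$, with $c$ and $\bar c$ in the same triangle. Then
\begin{equation}\label{match}
h(c)+h(\bar c)=h(c')+h(\bar c'),
\end{equation}
and both sides equal $N_v$. Conversely, a finitely supported function $h$ with values in $\Z_{\ge0}$ which satisfies \eqref{match} comes from a unique multicurve. The numbers $N_v$ also determine the multicurve. We set
\begin{equation}\label{g}
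g_v=h(c)+h(c')-N_v=h(c)-h(\bar c')=h(c')-h(\bar c).
\end{equation}

\subsection{Trace functions}
Suppose that $\gamma$ crosses the sides $v_1,\dots,v_N$ in this cyclic order. Each corner cut off by $\gamma$ gives an arrow between two consecutive elements of $\Z/N\Z$. Call $D\subset\Z/N\Z$ \emph{closed} if $l\to l'$ and $l'\in D$ imply $l\in D$. Let $T=\left[\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right]$. Let $T_l=T$ if $l\to l+1$, and let $T_l$ be the transpose $T^t$ otherwise. Define
\begin{equation}\label{trace}
t_\gamma=\tr\prod_{l=1}^N\left(\begin{bmatrix}A_{v_l}^{1/2}&0\\0&A_{v_l}^{-1/2}\end{bmatrix}T_l\right)
=\prod_{l=1}^NA_{v_l}^{1/2}\sum_{D\text{ closed}}\ \prod_{l\in D}A_{v_l}^{-1}.
\end{equation}
Define $S_n$ by $S_n(x+x^{-1})=x^n+x^{n-2}+\dots+x^{-n}$. For $\mu=\sum n_j\gamma_j$, set
$$t_\mu=\prod_jt_{\gamma_j}^{n_j},\qquad b_\mu=\prod_jS_{n_j}(t_{\gamma_j}),\qquad \Psi_\mu=\prod_vA_v^{N_v/2}.$$
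The $t_\mu$ are linearly independent, since their highest monomials $\Psi_\mu$ are distinct. We use two known facts.
\begin{enumerate}
\item[(T1)] Let $\Sigma_0$ be a finite union of triangles. Positive real values of the $A_v$ on its interior sides are the shear coordinates on the space of marked hyperbolic structures on $\Sigma_0$ with geodesic sides and ideal vertices. For a curve $\gamma$ in $\Sigma_0$ of geodesic length $l$, we have $t_\gamma=2\cosh(l/2)$. See \cite{FG07}.
\item[(T2)] The \emph{skein algebra} of $\Sigma$ is the free $\Z$-module on multicurves with the following product. Superimpose two multicurves, replace each crossing by the sum of its two resolutions, and replace each contractible loop by $-2$. The map $\mu\mapsto t_\mu$ is a ring homomorphism. This is the case $\omega=1$ of \cite{BW11}; see also \cite{T14}.
\end{enumerate}

\subsection{Highest $\ell$-weights}
The order of $\prod_wA_w^{N_w}$ at $v$ is
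$$\sum_{u\to v}N_u-\sum_{v\to w}N_w=h(c)-h(\bar c)+h(c')-h(\bar c')=2g_v.$$
So $\Psi_\mu$ is a triple of rational functions with $\ord_v\Psi_\mu=g_v$. We fix the square root by $\Psi_{\mu,i}(\infty)=q^{(\beta_i,\lambda)}$, where $\lambda=\frac12\sum N_{(j,a)}\beta_j$. For a curve $\gamma$, the zeros and poles of $\Psi_{\gamma,i}$ lie in one coset of $\Gamma$, and their orders add up to zero. Hence $\Psi_{\gamma,i}(0)\Psi_{\gamma,i}(\infty)\in\Gamma$. The square of this number is $1$, so it equals $1$. Thus
$$L(\mu):=L(\Psi_\mu)$$
is defined for every multicurve $\mu$.

The next proof runs the algorithm of \cite{FM01}, \cite{FJM22} around an ideal vertex.

\begin{prp}\label{necessary}
If $L(\Psi)$ is finite-dimensional, then there is a unique multicurve $\mu$ with $\Psi_i=\pm\Psi_{\mu,i}$, $i\in\mathrm I$. The module is in $\cC$ exactly when all signs are positive.
\end{prp}
\begin{proof}
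Let $c$ be an arrow $v_0\to v_1$. It extends uniquely to a line $\dots\to v_0\to v_1\to v_2\to\cdots$ which uses only two colors. The $v_l$ are distinct, and there are no other arrows between them. Set $h(c)=\sum_{l\ge1}\ord_{v_l}\Psi$. We claim that $h(c)\ge0$.

Put $m^{(0)}=\Psi$, $p_0=0$, and
$$p_l=\max(0,-\ord_{v_l}m^{(l-1)}),\qquad m^{(l)}=m^{(l-1)}A_{v_l}^{-p_l}.$$
Suppose that $m^{(l-1)}$ occurs in $\chi_q(L(\Psi))$. It lies in a block of Lemma \ref{rank one} for the color of $v_l$. The order at $v_l$ is constant on this block. Since $m^{(l-1)}/\Psi$ does not involve $A_{v_l}$, the block also contains $m^{(l)}$. Thus all $m^{(l)}$ occur, and so $p_l=0$ for large $l$. Summing the inequalities $p_l\ge p_{l-1}-\ord_{v_l}\Psi$ proves the claim.

In particular, the sum of the orders of $\Psi$ along each line is non-negative. The sum over all lines with colors $i,j$ is zero, because $\Psi_i$ and $\Psi_j$ are finite and non-zero at $0$ and $\infty$. So the sum along each line is zero, and $h$ has finite support.

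By construction, $\ord_v\Psi=h(c)-h(\bar c')=h(c')-h(\bar c)$ for every $v$. Hence $h$ satisfies \eqref{match} and defines a multicurve $\mu$. By \eqref{g}, $\Psi_i/\Psi_{\mu,i}$ is constant, and the values at $0$ and $\infty$ show that it is $\pm1$. Uniqueness follows from the independence of the affine roots. The last assertion follows from \eqref{nondeg}.
\end{proof}

The signs can be removed by changing the signs of $X_i^+(z)$ and $K_i^\pm(z)$. So nothing is lost by working in $\cC$.

\section{Modules attached to curves}\label{sec modules}

In this section we show that $t_\mu$ is a $q$-character. To pass to coverings of $\Sigma$, we need a version of \eqref{Dr} for other quivers.

\subsection{Weighted quivers}
Let $\kk$ be $\C$ or $\C(s)$. A \emph{weighted quiver} is a locally finite quiver $P$ without loops, with a linear form $\ell_e(z,y)=c_e(y-r_ez)$, $c_e,r_e\in\kk^\times$, for each arrow $e$.

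For a polynomial $\eta(z,y)$ and a monic polynomial $Q$ with roots $y_l$, put $\eta(z,Q)=\prod_l\eta(z,y_l)$ and $\eta(Q,z)=\prod_l\eta(y_l,z)$. These are polynomials in the coefficients of $Q$. The operators $Q_v$ below are analogs of the polynomial Cartan currents of \cite{FH15}.

\begin{dfn}
Let $\Phi_v\in\kk(z)^\times$, $v\in P$, be almost all equal to $1$, with all finite zeros and poles in $\kk^\times$. A \emph{$P$-module with framing $\Phi$} is a finite-dimensional space $M=\bigoplus M_d$, graded by finitely supported $d\in\Z_{\ge0}^P$, with the following data.

First, there are monic polynomials $Q_v(u)\in\End(M_d)[u]$ of degree $d_v$. Their coefficients commute and are simultaneously triangularizable, and all roots of the diagonal entries lie in $\kk^\times$. The multiset of joint eigenvalues of $(Q_v(u))_v$ is called the \emph{spectrum}.

Second, there are linear maps $x_v^\pm:\kk[z^{\pm1}]\to\End M$, whose values change $d_v$ by $\mp1$ and preserve the other degrees, such that
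\begin{gather}
Q_w(u)x_v^-(f)=x_v^-\big((u-z)^{\delta_{vw}}f\big)Q_w(u),\qquad
x_v^+(f)Q_w(u)=Q_w(u)x_v^+\big((u-z)^{\delta_{vw}}f\big),\label{Qx}\\
x_v^+(f)x_w^-(g)+x_w^-(g)x_v^+(f)=\delta_{vw}\sum_{a\in\kk^\times}\Res_{z=a}fg\,\psi_v\frac{dz}z,\label{xx}
\end{gather}
where
$$\psi_v(z)=\Phi_v(z)\prod_{e:v\to w}\ell_e(z,Q_w)\prod_{e:w\to v}\ell_e(Q_w,z)^{-1}.$$
\end{dfn}

Let $\sigma$ be the operator given by the sum of the roots of $Q_v$. By \eqref{Qx}, $[\sigma,x_v^\pm(f)]=\mp x_v^\pm(zf)$. So $x_v^\pm(f)$ depends only on finite jets of $f$ at finitely many points. Again by \eqref{Qx}, these points are roots of eigenvalues of $Q_v$. We may therefore take for $f$ any rational function regular at these points. We may also allow its values to be functions of the $Q_w$, $w\ne v$, since those commute with $x_v^\pm$.

A map of quivers is a \emph{covering} if it is bijective on the arrows into each vertex and on the arrows out of each vertex.

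\begin{lem}\label{fold}
Let $\pi:P'\to P$ be a covering of weighted quivers with $r_{\pi e}=r_e$. Let $a_v\in\kk^\times$, $v\in P'$, satisfy $a_w=r_ea_v$ for each arrow $e:v\to w$, and let them be distinct on each fiber of $\pi$. Let $M$ be a $P'$-module such that $\Phi_v$ and the eigenvalues of $Q_v$ have no finite zeros or poles other than $a_v$. Then $M$ has a structure of a $P$-module with
$$Q_{\bar v}=\prod_{\pi v=\bar v}Q_v,\qquad \Phi_{\bar v}=\prod_{\pi v=\bar v}\Phi_v.$$
\end{lem}
\begin{proof}
For $v,w\in P'$ consider the polynomial
$$\eta_{vw}=\prod_{\bar e:\pi v\to\pi w}\ell_{\bar e}\Big/\prod_{e:v\to w}\ell_e.$$
Each of its linear factors comes from an arrow whose lift at $v$ ends at some $w'\ne w$ in the fiber of $w$. Since $a_{w'}\neq a_w$, we have $\eta_{vw}(a_v,a_w)\ne0$. Set
$$\varphi_v^+(z)=\frac{\Phi_{\pi v}(z)}{\Phi_v(z)}\prod_w\eta_{vw}(z,Q_w),\qquad \varphi_v^-(z)=\prod_w\eta_{wv}(Q_w,z)^{-1}.$$
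These functions are regular at $a_v$ and do not involve $Q_v$. Moreover, $\psi_{\pi v}=\varphi_v^+\varphi_v^-\psi_v$. Define
$$x^\pm_{\bar v}(f)=\sum_{\pi v=\bar v}x_v^\pm(\varphi_v^\pm f).$$
Relations \eqref{Qx} are clear.

Let $v\ne w$, and write $x_v^+(z)$, $x_w^-(y)$ for the corresponding distributions. By \eqref{Qx},
$$\varphi_v^+(z)x_w^-(y)=\eta_{vw}(z,y)\,x_w^-(y)\varphi_v^+(z),\qquad
x_v^+(z)\varphi_w^-(y)=\eta_{vw}(z,y)^{-1}\varphi_w^-(y)x_v^+(z).$$
The two factors cancel, so $\varphi_v^+x_v^+$ and $\varphi_w^-x_w^-$ anticommute. The term with $v=w$ contributes the residue of $fg\,\psi_{\pi v}\,dz/z$ at $a_v$. All poles of $\psi_{\bar v}$ in $\kk^\times$ are among the $a_v$ with $\pi v=\bar v$. This proves \eqref{xx}.
\end{proof}

Let $\mathcal O\subset\C(s)$ be the ring of functions regular at $s=1$.

\begin{lem}\label{special}
Let $M$ be a $P$-module over $\C(s)$. Suppose that all $c_e,r_e$, all roots in the spectrum, and the leading coefficients and finite zeros and poles of the $\Phi_v$ are units of $\mathcal O$. Then there is a module over $\C$ whose weighted quiver, framing and spectrum are obtained by setting $s=1$.
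\end{lem}
\begin{proof}
Passing to composition factors, we may assume that $M$ is irreducible. Take a joint eigenvector $\xi$ of the $Q_v$ of minimal total degree. It is killed by all $x_v^+$. Let $M_{\mathcal O}$ be the $\mathcal O$-span of the vectors $x^-_{v_1}(z^{k_1})\cdots x^-_{v_n}(z^{k_n})\xi$.

Only finitely many sequences $(v_1,\dots,v_n)$ contribute. Each $x_v^-$ vanishes on the ideal generated by a monic polynomial whose roots are units of $\mathcal O$. Hence $M_{\mathcal O}$ is finitely generated. By \eqref{Qx}, it is stable under the coefficients of the $Q_v$.

The leading and constant coefficients of $\ell_e(Q_w,z)$ have unit eigenvalues, so they are invertible on $M_{\mathcal O}$. Therefore the expansions of $\psi_v$ at $\infty$ and $0$ preserve $M_{\mathcal O}$. By the residue theorem and \eqref{xx}, so do the $x_v^+(z^k)$. Since $M$ is irreducible, $M_{\mathcal O}$ is a lattice in $M$. The required module is $M_{\mathcal O}/(s-1)M_{\mathcal O}$. To compute its spectrum, intersect $M_{\mathcal O}$ with a flag stable under the $Q_v$.
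\end{proof}

\subsection{Towers of coverings}
Let $P_0$ be the weighted quiver with vertex set $\mathrm I$ and an arrow $i\to j$ for each $i\ne j$, with the form $\operatorname{sgn}(j-i)(y-q_k^{-1}z)$. Let $\Sigma'\to\Sigma$ be a covering. The quiver $P'$ of sides and corners of $\Sigma'$ covers $P_0$, and we pull back the forms. For a side $v$ over $(i,a)$ put $a_v=a$. Closed sets and the numbers $g_v$ are defined as before for any closed path without backtracking in the dual graph of $\Sigma'$.

\begin{prp}\label{tower}
Let $\gamma$ be such a path, and suppose that it is not a proper power. There is a $P'$-module with framing $\Phi_v=(z-a_v)^{g_v}$ whose spectrum consists of the tuples $\big((u-a_v)^{d_v(D)}\big)_v$, one for each closed $D$. Here $d_v(D)$ is the number of $l\in D$ with $v_l=v$.
\end{prp}
\begin{proof}
We argue for all coverings at once, by induction on the length of $\gamma$ minus the number of distinct triangles it visits.

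Suppose first that no triangle is visited twice. Then the sides crossed by $\gamma$ are distinct, and we regard $D$ as a set of sides. The only arrows between these sides are the corners cut off by $\gamma$. Let $M$ be spanned by the monomials $\xi_D$, $D$ closed, in anticommuting variables $\xi_v$. Let $Q_v$ act diagonally, with the required spectrum.

The eigenvalue of $\psi_v$ on $\xi_D$ is a constant times a power of $z-a_v$. Suppose that $\gamma$ does not cross $v$. Each visited triangle with side $v$ has the form $u\to w\to v\to u$, and contributes $d_u(D)-d_w(D)\ge0$ to the exponent. So $\psi_v$ has no pole, and we set $x_v^\pm=0$. If $\gamma$ crosses $v$, the exponent is
$$-1+\#\{u\text{ crossed by }\gamma: u\to v,\ u\notin D\}+\#\{w\in D: v\to w\}.$$
It equals $-1$ exactly when adding $v$ to $D$, or removing $v$ from $D$, gives another closed set. In that case the residue $\rho_v$ of $\psi_v\,dz/z$ does not depend on $D$. Define
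$$x_v^-(f)=f(a_v)\,\xi_v,\qquad x_v^+(f)=f(a_v)\,\rho_v\frac{\partial}{\partial\xi_v},$$
where monomials of non-closed sets are replaced by zero. Then \eqref{Qx} holds, and so does \eqref{xx} for $v=w$. For $v\ne w$, the two terms of \eqref{xx} lead from $\xi_D$ to $\xi_{D'}$ through $D\cup D'$ and $D\cap D'$. Both sets are closed when $D$ and $D'$ are, so the terms cancel.

Now suppose that some triangle is visited twice. The image $G$ of $\gamma$ in the dual graph has no vertices of valence one. It is not a circle, since $\gamma$ is not a proper power. So $H^1(G,\Z)$ has rank at least two, and it contains a non-zero class vanishing on $\gamma$. Extend this class to the whole dual graph, and let $\Sigma''\to\Sigma'$ be the corresponding covering with group $\Z$.

The path $\gamma$ lifts to a closed path $\gamma''$. This lift visits more triangles than $\gamma$. Indeed, otherwise its image would map isomorphically onto $G$, and the class would vanish on $G$. By induction there is a module for $\gamma''$ over the quiver $P''$ of $\Sigma''$.

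Choose a $\Z$-equivariant function $\kappa$ from the vertices of $P''$ to $\Z$. Extend scalars to $\C(s)$ and rescale the variable at each vertex $v$, so that $a_v$ becomes $a_vs^{\kappa(v)}$. This multiplies $r_e$ by $s^{\kappa(w)-\kappa(v)}$ for $e:v\to w$, and multiplies $c_e$ by a power of $s$. The new $r_e$ depends only on the image of $e$ in $P'$. The points $a_vs^{\kappa(v)}$ are distinct on each fiber. Lemma \ref{fold} gives a module over $P'$ with these new $r_e$ and the original $c_e$. Lemma \ref{special} then gives the required module.
\end{proof}

\begin{cor}\label{effective}
For every multicurve $\mu$, there is a module in $\cC$ with $q$-character $t_\mu$. The irreducible modules in $\cC$ are the $L(\mu)$, and their $q$-characters form a basis of the $\Z$-span of the $t_\mu$.
\end{cor}
\begin{proof}
A curve $\gamma$ is not a proper power. Apply Proposition \ref{tower} with $\Sigma'=\Sigma$, and then Lemma \ref{fold} to the covering of $P_0$. After rescaling the $x_i^+$, we obtain a $P_0$-module with framing $\Psi_\gamma$. Let $K_i^\pm(z)$ be the expansions of $\psi_i$, and put
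$$X^+_{i,r}=x_i^+(z^r)/(q-q^{-1}),\qquad X^-_{i,r}=x_i^-(z^r).$$
Since $\ell_{i\to j}(z,w)/\ell_{j\to i}(w,z)=A_{j,w}(z)_i^{-1}$, this is a $\tU$-module with $q$-character $t_\gamma$. By Proposition \ref{descent}, the direct sum of its composition factors is in $\cC$. Tensor products give all $t_\mu$.

By Proposition \ref{necessary}, $t_\mu$ is the sum of $\chi_q(L(\mu))$ and of $q$-characters of modules $L(\nu)$ with smaller $\sum_vN_v$. The remaining claims follow by induction on this sum.
\end{proof}

\section{The $q$-characters of irreducible modules}\label{sec char}

\subsection{Positivity}
By a \emph{positive point} we mean a choice of positive real values for all $A_v^{1/2}$. Every $q$-character is non-negative at positive points.

\begin{lem}\label{dominate}
Let $F=\sum c_\nu t_\nu$ be a finite sum with all $c_\nu\ne0$. If $0\le F\le t_\mu$ at all positive points, then every $\nu$ in the sum satisfies $\nu\le\mu$.
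\end{lem}
\begin{proof}
Choose $\Sigma_0$ as in (T1), containing all the multicurves involved. Let $\delta$ be a curve in $\Sigma_0$ disjoint from $\mu$. Starting from any hyperbolic structure, twist along $\delta$ by a distance $x\in\mathbb R$. The function $t_\mu$ does not change. Each $t_\nu$ is a Laurent polynomial in $e^{x/2}$, because the twist inserts into the holonomy a conjugate of $\operatorname{diag}(e^{x/2},e^{-x/2})$ at each crossing with $\delta$. Being bounded, $F$ does not depend on $x$.

Taking $x$ equal to the length of $\delta$, we see that $F$ is invariant under the Dehn twist along $\delta$. By linear independence, this twist permutes the finitely many $\nu$. A curve which is not disjoint from $\delta$ has an infinite orbit \cite[Proposition 3.2]{FaM12}. So all $\nu$ are disjoint from $\delta$.

Apply this first to the components of $\mu$, and then to the components of the $\nu$. We find that all these curves are pairwise disjoint. Thus $F$ is a polynomial in their trace functions, and $t_\mu$ is a monomial. The lengths of distinct disjoint curves are part of a system of Fenchel-Nielsen coordinates, so they take arbitrary positive values. Letting one length tend to infinity, we see that the degree of $F$ in each variable is at most that of $t_\mu$.
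\end{proof}

Apply the lemma to the composition factors of the module in Corollary \ref{effective}. We obtain
\begin{equation}\label{unitri}
t_\mu=\chi_q(L(\mu))+\sum_{\nu<\mu}c_{\mu\nu}\,\chi_q(L(\nu)),\qquad c_{\mu\nu}\in\Z_{\ge0}.
\end{equation}

Fix distinct disjoint curves $\gamma_1,\dots,\gamma_r$. For $n\in\Z_{\ge0}^r$, write $L(n)=L(\sum n_j\gamma_j)$ and $t^n=\prod t_{\gamma_j}^{n_j}$. By \eqref{unitri}, $\chi_q(L(n))$ is the sum of $t^n$ and a combination of the $t^m$ with $m<n$.

\begin{lem}\label{parity}
If $L(m)$ is a composition factor of a module with $q$-character $t^n$, then $n-m\in2\Z_{\ge0}^r$.
\end{lem}
\begin{proof}
Substitute $t_{\gamma_j}=x_j+x_j^{-1}$ into $\chi_q(L(m))$, and write the result as $\sum_{a\in\Z^r}F_ax^a$. Then $F_m=1$. It is enough to show that $F_a\ge0$ for all $m$ and $a$. Indeed, $x^m$ then occurs in $\prod(x_j+x_j^{-1})^{n_j}$.

In the dual graph, take the union of all hexagons which meet the paths of the $\gamma_j$. Let $\Sigma_1$ be a compact regular neighborhood of this graph. The graph has no vertices of valence one, and all vertices on the $\gamma_j$ are trivalent in it. So a $\gamma_j$ parallel to the boundary of $\Sigma_1$ would always turn in the same direction. This is impossible, since ideal vertices have infinite valence. Hence the $\gamma_j$ extend to a pants decomposition of $\Sigma_1$ in which they are interior curves.

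For $a\in\Z^r$, let $\delta(a)$ be the multicurve with the following Dehn-Thurston coordinates \cite{PH92}. At $\gamma_j$ the intersection number is $2$ and the twist is $a_j$. All other coordinates are zero. The $\delta(a)$ are distinct, and each of their components crosses some $\gamma_j$.

Let $\mathcal J$ be the span of those $t_\nu$ for which $\nu$ is disjoint from at least one $\gamma_j$. It is stable under multiplication by all $t_{\gamma_j}$. Of the four resolutions of $\gamma_j\cup\delta(a)$, two are $\delta(a\pm e_j)$, and the other two are disjoint from $\gamma_j$. By (T2),
$$\chi_q(L(m))\,t_{\delta(0)}\equiv\sum_aF_a\,t_{\delta(a)}\pmod{\mathcal J}.$$
The relation $\delta(a)\le\nu$ is impossible if $\nu$ is disjoint from some $\gamma_j$, or if $\nu=\delta(a')$ with $a'\ne a$. By \eqref{unitri}, $F_a$ is the multiplicity of $L(\delta(a))$ in a module with $q$-character $\chi_q(L(m))\,t_{\delta(0)}$. So $F_a\ge0$.
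\end{proof}

In particular, $\chi_q(L(\mu))=t_\mu$ when all components of $\mu$ have multiplicity one. For distinct disjoint curves this gives
\begin{equation}\label{commute}
L(\gamma)\otimes L(\gamma')\cong L(\gamma+\gamma')\cong L(\gamma')\otimes L(\gamma).
\end{equation}

\subsection{Parallel curves}

\begin{prp}\label{TL}
Let $\gamma$ be a curve. The module $X=L(\gamma)$ is self-dual and has superdimension $\pm2$. There are self-dual direct summands $X^{(n)}$ of $X^{\otimes n}$ such that $X^{(0)}=\C$, $X^{(1)}=X$, and
$$X^{(n)}\otimes X\cong X^{(n+1)}\oplus X^{(n-1)},\qquad n\ge1.$$
\end{prp}
\begin{proof}
By \eqref{trace}, the lowest weight vector $\xi$ of $X$ has $\ell$-weight $\Psi_\gamma^{-1}$. It has the same parity as the highest weight vector, since the dual graph is bipartite. Let $\xi^*$ be the highest weight vector of $X^*$. By \eqref{triang}, $\xi\otimes\xi^*$ is an eigenvector of the $K_i^+(z)$, and its $\ell$-weight is the product of those of $\xi$ and $\xi^*$. The invariant pairing $X\otimes X^*\to\C$ is non-zero on it. So $\xi^*$ has $\ell$-weight $\Psi_\gamma$, and $X^*\cong X$.

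Up to sign, the superdimension is $\sum_D(-1)^{|D|}=\tr\prod_l(\epsilon T_l)$, where $\epsilon=\operatorname{diag}(1,-1)$. The matrices $\epsilon T$ and $\epsilon T^t$ are involutions, and the cube of their product is $-1$. Modulo $\pm1$, they therefore multiply as two transpositions of three letters. As $\gamma$ enters a triangle, record the punctures of the sphere lying under the left, right and opposite vertices. A left turn exchanges the last two entries, and a right turn exchanges the first and the last. Since $\gamma$ is closed, the product of these transpositions is trivial. Hence $\prod_l(\epsilon T_l)=\pm1$, and the superdimension is $\pm2$.

Since the square of the antipode is the identity, the graded transpose of the invariant form on $X$ is again invariant. So the form is symmetric or skew-symmetric in the graded sense. The composition $\C\to X\otimes X\to\C$ of the inverse form and the form is then the superdimension up to sign. These two maps define a monoidal functor from the Temperley-Lieb category with loop value $\pm2$. At this value all Jones-Wenzl projectors exist and satisfy the Clebsch-Gordan rule. Their images are the $X^{(n)}$.
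\end{proof}

\subsection{The character formula}

\begin{thm}\label{main}
The irreducible modules in $\cC$ are the $L(\mu)$, where $\mu=\sum_jn_j\gamma_j$ runs over the multicurves on $\Sigma$. We have
$$L(\mu)\cong\bigotimes_jL(\gamma_j)^{(n_j)},\qquad \chi_q(L(\mu))=b_\mu=\prod_jS_{n_j}(t_{\gamma_j}).$$
The Grothendieck ring of $\cC$ is isomorphic to the skein algebra of $\Sigma$. The multiplicity of $L(\kappa)$ in $L(\mu)\otimes L(\nu)$ is the coefficient of $b_\kappa$ in $b_\mu b_\nu$.
\end{thm}
\begin{proof}
Put $X_j=L(\gamma_j)$ and $M(n)=\bigotimes_jX_j^{(n_j)}$, with $M(n)=0$ if some $n_j=-1$. The $q$-character of $M(n)$ is $b_\mu$. By \eqref{commute}, the classes of the $X_j$ commute in the split Grothendieck ring, and the class of $M(n)$ is $\prod S_{n_j}([X_j])$. The Krull-Schmidt theorem gives
$$M(n)\otimes X_j\cong M(n+e_j)\oplus M(n-e_j).$$

We prove that $M(n)$ is irreducible by induction on $\sum n_j$. Suppose that it is not. Since $L(n)$ occurs in it once, $M(n)$ has an irreducible submodule or quotient different from $L(n)$. By \eqref{unitri} and Lemma \ref{parity}, this module is $L(m)$ with $m\le n$ and $m_j\le n_j-2$ for some $j$. By induction, the modules $M(m)$, $M(m\pm e_j)$, $M(n-e_j)$ and $M(n-2e_j)$ are irreducible or zero. Since $X_j$ is self-dual,
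\begin{align*}
\dim\Hom(M(m),M(n))+\delta_{m,n-2e_j}&=\dim\Hom\big(M(m),M(n-e_j)\otimes X_j\big)\\
&=\dim\Hom\big(M(m+e_j)\oplus M(m-e_j),M(n-e_j)\big)\\
&=\delta_{m,n-2e_j}.
\end{align*}
So $\Hom(L(m),M(n))=0$. The same computation with the two arguments exchanged gives $\Hom(M(n),L(m))=0$. This is a contradiction.

The other statements follow from Corollary \ref{effective}, Proposition \ref{mult} and (T2).
\end{proof}

\begin{cor}\label{dim}
Every $L(\mu)$ is self-dual and has superdimension $\pm\prod_j(n_j+1)$. The dimensions are
$$\dim L(\gamma)=\tr(T_1\cdots T_N),\qquad \dim L(\mu)=\prod_jS_{n_j}(\dim L(\gamma_j)).$$
If $\mu$ and $\nu$ are disjoint, then $L(\mu)\otimes L(\nu)$ is a direct sum of irreducible modules, given by the Clebsch-Gordan rule in each component. \qed
\end{cor}

Here are some examples.
\begin{enumerate}
\item A hexagon $\gamma$ gives dimension $\tr(TT^t)^3=18$, and $t_\gamma$ is the $q$-character displayed in \cite[Section 5.2]{DM26}. We have $L(\gamma)\otimes L(\gamma)\cong L(2\gamma)\oplus\C$, with dimensions $323$ and $1$.
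\item Let $q_1,q_2,q_3$ be distinct. The hexagons with parameters $b$ and $bq_i^{\pm2}$ cross once. The two resolutions cross $10$ and $12$ sides, and give dimensions $66$ and $258$. Any other two hexagons are disjoint. This recovers all seven special values of $z$ in \cite[Section 5.3]{DM26}, with their composition factors.
\item Let $q_2=q_1^k$, $k\ge1$. There are two paths from $(3,a)$ to $(3,aq_2^{-2})$ which use two colors each, of lengths $2k$ and $2$. Together they form a curve, of dimension $\tr\big(T^{2k}(T^t)^2\big)=4k+2$. This is the number of terms in a series of $qq$-characters found at resonance in \cite{FJM22}.
\end{enumerate}

\section{The $R$-matrix}\label{sec R}

The module $L(\mu)(z)$ corresponds to the translate of $\mu$ by $z\in\C^\times$. For all but finitely many $z$, this translate and $\nu$ visit no common triangle. Then $L(\mu)(z)\otimes L(\nu)$ is irreducible, and there is a unique intertwiner
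$$\check R_{\mu\nu}(z):L(\mu)(z)\otimes L(\nu)\to L(\nu)\otimes L(\mu)(z)$$
which preserves the product of the highest weight vectors. It solves a linear system with coefficients in $\C[z^{\pm1}]$, so it is a rational function of $z$. Since $\mu$ can be translated, it is enough to study the point $z=1$.

\begin{thm}\label{R thm}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] The multicurves $\mu$ and $\nu$ are disjoint.
\item[(b)] The module $L(\mu)\otimes L(\nu)$ is completely reducible.
\item[(c)] Both $\check R_{\mu\nu}(z)$ and its inverse are regular at $z=1$.
\item[(d)] We have $L(\mu)\otimes L(\nu)\cong L(\nu)\otimes L(\mu)$.
\end{enumerate}
The module $L(\mu)\otimes L(\nu)$ is irreducible if and only if these conditions hold and $\mu,\nu$ have no common component.
\end{thm}
\begin{proof}
Corollary \ref{dim} shows that (a) implies (b). It also shows that (b) implies (d), since the two products are dual to each other. Clearly (c) implies (d).

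We prove that (a) implies (c). First let $\mu$ and $\nu$ be curves. The leading Laurent coefficient $R_0$ of $\check R_{\mu\nu}(z)$ at $z=1$ is a non-zero intertwiner. If $\mu\ne\nu$, it is invertible by \eqref{commute}, and the normalization excludes a pole. If $\mu=\nu$, then $R_0$ lies in $\End(L(2\mu)\oplus\C)=\C\times\C$, so $R_0^2\ne0$. The identity $\check R_{\mu\mu}(z^{-1})\check R_{\mu\mu}(z)=1$ then shows that there is no pole and that $R_0$ is invertible.

In general, let $M$ and $M'$ be the tensor products of the modules $L(\gamma)$ over the components of $\mu$ and of $\nu$, taken with multiplicities. They are completely reducible and contain $L(\mu)$ and $L(\nu)$ once. A product of $R$-matrices of curves gives an intertwiner $M(z)\otimes M'\to M'\otimes M(z)$ which is regular and invertible at $z=1$. For generic $z$ it preserves isotypic components. So it is block diagonal, and $\check R_{\mu\nu}(z)$ is one of the blocks. This proves (c).

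Finally, assume (d), and put $W=L(\mu)\otimes L(\nu)$. Let $\mu'$ and $\nu'$ be obtained from $\mu$ and $\nu$ by deleting all copies of their common components. Let $m_j$ and $n_j$ be the multiplicities of these components in $\mu$ and $\nu$. By Theorem \ref{main}, $W$ is a direct sum of $p=\prod_j(\min(m_j,n_j)+1)$ modules of the form $L(\kappa)\otimes L(\mu')\otimes L(\nu')$. By self-duality and Corollary \ref{dim},
$$\dim\End W=\dim\Hom\big(L(\mu)\otimes L(\mu),L(\nu)\otimes L(\nu)\big)=p.$$
Hence the endomorphisms of $W$ are spanned by the projectors onto these summands.

By (d), $W$ is self-dual. So each irreducible submodule of $W$ is also a quotient, and thus is the image of an endomorphism. It must then be one of the summands. Therefore $L(\mu')\otimes L(\nu')$ is irreducible, and $b_{\mu'}b_{\nu'}=b_{\kappa'}$ for some multicurve $\kappa'$. At positive points all $t_\gamma$ are at least $2$, so $b_{\mu'}$ and $b_{\nu'}$ lie between $1$ and $b_{\kappa'}\le t_{\kappa'}$. Lemma \ref{dominate} gives $\mu'\le\kappa'$ and $\nu'\le\kappa'$. This proves (a).

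The last assertion follows from the Clebsch-Gordan rule.
\end{proof}

\begin{cor}
A tensor product of irreducible modules in $\cC$ is irreducible if and only if the product of every two factors is irreducible. The prime irreducible modules are the $L(n\gamma)$, $n\ge1$, and the factorization into primes is unique. The tensor square of every non-trivial irreducible module in $\cC$ is reducible.
\end{cor}
\begin{proof}
The Grothendieck ring is commutative, so any two factors of an irreducible product have an irreducible product. By Theorems \ref{main} and \ref{R thm}, a product is therefore irreducible exactly when the multicurves are pairwise disjoint and have no common components. It then corresponds to their sum. All claims follow.
\end{proof}

\begin{rmk}
For multicurves without common components, Theorem \ref{R thm} says that the tensor product is reducible exactly when the $R$-matrix or its inverse has a pole. This is the analog of \cite[Theorem 6.7]{FM01} expected in \cite{DM26}. When there are common components, the poles detect the failure of complete reducibility instead.
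\end{rmk}

\end{document}
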